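\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[Lines on smooth surfaces]{A short proof of the Bauer--Rams bound:\\
a smooth surface contains at most $9d(d-2)$ lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bauer and Rams proved that a smooth surface of degree $d\ge3$ in $\PP^3$, in characteristic $0$ or $p>d$, contains at most $11d^2-30d+18$ lines. We give a short self-contained proof by computing one non-negative intersection number. The same computation gives the stronger bound $9d(d-2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ell(X)$ be the number of lines on a smooth surface $X\subset\PP^3$ of degree $d\geq 3$.

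\subsection*{Known results}
Over $\mathbb C$, Salmon and Clebsch \cite{Sa,Cl} showed that $\ell(X)\le d(11d-24)$, and Segre \cite{Se} stated the bound $(d-2)(11d-6)$. Bauer and Rams \cite[Theorem~1.1]{BR} proved
\[
\ell(X)\le 11d^2-30d+18
\]
in characteristic $0$ or $p>d$. Rams and Sch\"utt proved the sharp bound $64$ for $d=4$ in characteristic other than $2$ and $3$ \cite{RS4}, and the bound $127$ for $d=5$ in characteristic $0$ \cite{RS5}. To my knowledge, the Bauer--Rams bound is the best known for $d\ge6$ (see \cite{AV} for a recent use), and theirs is its only proof for general $d$.

That proof divides the lines into Segre's first and second kinds. It shows that lines of the second kind are multiple components of the flecnodal divisor, and it quotes Segre's bound on the number of lines meeting a line of the first kind. It ends with a five-step case analysis of configurations of coplanar lines. It also relies on theorems of Zak, McCrory--Shifrin and Voloch.

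\subsection*{What is new}
The proof below treats all lines alike. It needs neither their multiplicities, nor Segre's bound, nor an analysis of configurations. It quotes only textbook facts: adjunction, elimination of indeterminacy on a surface, and intersection theory on a $\PP^1$-bundle. It also lowers the leading coefficient from $11$ to $9$.

\begin{theorem}
Let $X\subset\PP^3$ be a smooth surface of degree $d\ge3$ over a field of characteristic $0$ or $p>d$. Then
\begin{equation}\label{eq:main}
\ell(X)\ \le\ d(11d-24)-2d(d-3)\,\frac{3d-2}{3d-4}.
\end{equation}
In particular,
\[
\ell(X)\ \le\ 9d(d-2)\ =\ (11d^2-30d+18)-2(d-3)^2\ \le\ 11d^2-30d+18 .
\]
\end{theorem}

For $d=6,7,8$, inequality \eqref{eq:main} gives $210$, $308$, $424$ in place of $234$, $347$, $482$.

\subsection*{The idea}
The pairs (point of $X$, line with contact of order at least $4$ there) form a curve $\Gamma$. This curve has degree $d(11d-24)$ in $\PP^3$ and degree $2d(d-3)(3d-2)$ in the Grassmannian. Each line on $X$ gives a component of $\Gamma$, but that component has degree $0$ in the Grassmannian, since only the point moves. So the other components carry all of the second degree.

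Now the two asymptotic tangents at a point are the roots of a quadratic form. It follows that along a curve of degree $e$ on $X$, their degrees in the Grassmannian add up to at most $(3d-4)e$. Hence the other components of $\Gamma$ have large degree in $\PP^3$, which leaves less room for lines. The finitely many points where the quadratic form vanishes are handled by blowing them up.

\subsection*{Credit}
The curve $\Gamma$ and its two degrees are classical \cite{Sa,Sch}. See \cite[\S11.2]{EH} for contact loci in the space of pointed lines, and \cite{MS} for the surface of asymptotic directions. Lemma~\ref{lem:zeros}(a) appears in \cite{BR}, where it is deduced from Zak's theorem. Lemma~\ref{lem:monge} is a case of the Monge--Salmon--Cayley theorem, due to Voloch \cite{Vo} in characteristic $p>d$ (see also \cite{Ko}). We prove both directly, the second by an algebraic form of the classical differential argument.

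\section{Asymptotic tangents}

We may assume that the ground field $k$ is algebraically closed and that $X$ contains a line. By adjunction, a line $L\subset X$ has $L^2=2-d<0$, so it cannot move in a family. Thus the lines on $X$ form a zero-dimensional closed subset of the Grassmannian, and $\ell=\ell(X)$ is finite.

Write $V=k^4$ and $X=\{f=0\}$. For $x\in V$, let $D^j_x$ be the symmetric $j$-linear form on $V$ given by the $j$-th partial derivatives of $f$ at $x$. Put $f_j(x,v)=D^j_x(v,\dots,v)$. Since $d!\ne0$ in $k$, we have Taylor's formula
\begin{equation}\label{eq:taylor}
f(x+tv)=\sum_{j=0}^d f_j(x,v)\,\frac{t^j}{j!}.
\end{equation}

As $X$ is smooth, the kernel $\cW$ of $D^1\colon V\otimes\cO_X\to\cO_X(d-1)$ is a bundle of rank $3$. It contains $\cO_X(-1)$ by Euler's identity. The Pl\"ucker vectors $x\wedge v$, with $v\in\cW_x$, of the tangent lines of $X$ form a rank $2$ subbundle
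\[
\cT=\cO_X(-1)\otimes\bigl(\cW/\cO_X(-1)\bigr)\ \subset\ \textstyle\bigwedge^2V\otimes\cO_X .
\]
If $h$ is the hyperplane class, Whitney's formula gives
\begin{equation}\label{eq:chern}
c(\cT)=\frac{(1-h)^4}{(1-2h)(1+(d-2)h)}=1-dh+(d^2-2d+2)h^2 .
\end{equation}

By homogeneity, $f(x+t(v+ax))=\sum_j(1+at)^{d-j}f_j(x,v)\,t^j/j!$. So wherever $f_0,\dots,f_{j-1}$ vanish, $f_j(x,v)$ depends on $v$ only modulo $x$. Moreover, replacing $(x,v)$ by $(ax,a^{-1}v)$ multiplies $f_j$ by $a^{d-2j}$. Therefore:
\begin{itemize}
\item $q(x\wedge v)=f_2(x,v)$ is a quadratic form on $\cT$ with values in $\cO_X(d-4)$;
\item $g(x\wedge v)=f_3(x,v)$ is well defined wherever $q(x\wedge v)=0$. It is homogeneous of degree $3$ in $x\wedge v$, with values in $\cO_X(d-6)$.
\end{itemize}
The form $q$ is the second fundamental form, and its roots are the \emph{asymptotic tangents}. A \emph{zero} of $q$ is a point of $X$ where all three of its coefficients in a local frame vanish. The \emph{order} of $q$ at a point is the least order of vanishing of these coefficients.

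\begin{lemma}\label{lem:zeros}
\textup{(a)} The form $q$ has finitely many zeros.

\textup{(b)} At a point lying on $n$ lines of $X$, the order of $q$ is at least $n-2$.
\end{lemma}

\begin{proof}
(a) Suppose that $q$ vanishes along an integral curve $C$. For $[x]\in C$, the quadratic form $f_2(x,\cdot)$ vanishes on the hyperplane $f_1(x,\cdot)=0$. So $f_2(x,\cdot)=f_1(x,\cdot)\,a_x$ for a unique linear form $a_x$ on $V$. Since $f_1(x,\cdot)$ is never zero, the coefficients of $a_x$ are regular in $x$. They are homogeneous of degree $(d-2)-(d-1)=-1$, so they are sections of $\cO_C(-1)$ and must vanish. Thus $D_x^2=0$. Euler's identity then gives $(d-1)D^1_x=D^2_x(x,\cdot)=0$, contradicting smoothness.

(b) Choose affine coordinates $s,t,z$ centred at the point, with tangent plane $z=0$. Formally, $X$ is a graph $z=\varphi(s,t)$ with $\varphi\in k[[s,t]]$. The $n$ lines lie in the plane $z=0$ and give $n$ non-proportional linear factors of $\varphi$. So $\varphi$ has order at least $n$. Differentiating $f(1,s,t,\varphi)=0$ twice shows that the matrix of $q$ is $-\partial f/\partial z$ times the Hessian matrix of $\varphi$, whose entries have order at least $n-2$.
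\end{proof}

\begin{lemma}\label{lem:monge}
At a general point of $X$, the form $g$ does not vanish at any root of $q$.
\end{lemma}

\begin{proof}
We first check that $q$ is generically nondegenerate. Choose coordinates so that $X$ contains the line $L=\{x_2=x_3=0\}$. At $x=(1,t,0,0)$ the gradient of $f$ has the form $(0,0,A(t),B(t))$. By smoothness, $\partial f/\partial x_2$ and $\partial f/\partial x_3$ have no common zero on $L$, so the rational function $A/B$ has degree $d-1$. As $d-1\neq0$ in $k$, its derivative is not zero. The vectors $u_1=(0,1,0,0)$ and $u_2=(0,0,B,-A)$ of $\cW_x$ satisfy
\[
D^2_x(u_1,u_1)=0,\qquad D^2_x(u_1,u_2)=A'B-AB'\not\equiv0 .
\]
So $q$ is nondegenerate at some point of $L$, and hence at a general point of $X$.

Now let $x=(1,x_1,x_2,x_3)$ be the generic point of $X$. The roots of $q$ at $x$ are defined over a separable extension $K$ of $k(X)$ of degree at most $2$. If the lemma fails, there is a nonzero $v=(0,v_1,v_2,v_3)\in K^4$ with
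\[
f_1(x,v)=f_2(x,v)=f_3(x,v)=0 .
\]
Since $f_1(x,v)=0$ and $K/k(X)$ is separable, there is a $k$-derivation $\delta$ of $K$ with $\delta x=v$. Put $w=\delta v$. The chain rule gives
\begin{equation}\label{eq:chain}
\delta\bigl(f_j(x,v)\bigr)=f_{j+1}(x,v)+j\,D^j_x(v,\dots,v,w).
\end{equation}
For $j=1,2$ this says that $D^1_x(w)=0$ and $D^2_x(v,w)=0$. An isotropic line of a nondegenerate binary form is its own orthogonal, so $w\in Kv+Kx$. Comparing first coordinates, we get $w=\lambda v$ with $\lambda\in K$.

Now \eqref{eq:chain} reads $f_{j+1}=\delta f_j-j\lambda f_j$ at $(x,v)$, so $f_j(x,v)=0$ for all $j$ by induction. By \eqref{eq:taylor}, $X$ contains a line through its generic point. This contradicts the finiteness of $\ell$.
\end{proof}

\section{Proof of the theorem}

Pullbacks of bundles, forms and divisor classes are denoted by the same letters.

\subsection*{Step 1: Remove the zeros of $q$}
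By Lemma~\ref{lem:zeros}(a), $q$ has finitely many zeros. Blow up one of them, of order $m_1\ge1$, and divide $q$ by the $m_1$-th power of the equation of the exceptional curve. The new form again has finitely many zeros, and we repeat. This is the usual elimination of indeterminacy for the rational map $[q]\colon X\dashrightarrow\PP(\operatorname{Sym}^2\cT^*)$, so it stops after finitely many steps \cite[Ch.~4, \S3.3]{Sh}.

We obtain a smooth projective surface $S\to X$. Let $m_i\ge1$ be the order at the $i$-th centre, let $E_i$ be the total transform on $S$ of the $i$-th exceptional curve, and put $\Delta=\sum m_iE_i$. Then
\[
h\cdot\Delta=0,\qquad \Delta^2=-\sum m_i^2 .
\]
Dividing $q$ by the equation of $\Delta$ gives a quadratic form $\hat q$ on $\cT$ \emph{without zeros} on $S$. It takes values in a line bundle $\cM$ of class $(d-4)h-\Delta$.

Let $n_i$ be the number of lines of $X$ whose strict transforms pass through the $i$-th centre. If this centre lies on no earlier exceptional curve, then $n_i\le m_i+2$ by Lemma~\ref{lem:zeros}(b). Otherwise $n_i\le1$, because one blow-up separates all the lines through a point. In both cases
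\begin{equation}\label{eq:nm}
n_i\le 3m_i .
\end{equation}

\subsection*{Step 2: The other asymptotic tangent}
Let $P\to S$ be the $\PP^1$-bundle of one-dimensional subspaces of $\cT$. Its points are the pairs $(s,M)$, where $M$ is a line tangent to $X$ at the image of $s$. Let $\cU\subset\cT$ be the tautological line subbundle. Then $\sigma=-c_1(\cU)$ is the pullback of the Pl\"ucker class under $(s,M)\mapsto M$.

The equation $\hat q|_{\cU}=0$ defines a divisor $Y\subset P$ of class $2\sigma+(d-4)h-\Delta$. We claim that
\begin{equation}\label{eq:nef}
\bigl((3d-4)h-\sigma-\Delta\bigr)\cdot C\ \ge\ 0\qquad\text{for every curve } C\subset Y.
\end{equation}

On $Y$, take a local frame $e_1,e_2$ of $\cT$ with $e_1$ spanning $\cU$. Then
\[
\hat q(\xi e_1+\eta e_2)=\eta\,(\alpha\xi+\beta\eta),
\]
where $\alpha$ and $\beta$ have no common zero because $\hat q$ has no zeros. The kernel of the second factor is therefore a line subbundle $\cU'\subset\cT|_Y$, the other root of $\hat q$. The factorization gives an isomorphism
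\[
(\cT/\cU)\otimes(\cT/\cU')\cong\cM\qquad\text{on }Y.
\]
Put $\sigma'=-c_1(\cU')$. Since $c_1(\cT)=-dh$, we get $(\sigma-dh)+(\sigma'-dh)=(d-4)h-\Delta$, that is,
\[
\sigma'=(3d-4)h-\sigma-\Delta\qquad\text{on }Y.
\]
But $\cU'$ is a subbundle of the trivial bundle $\bigwedge^2V\otimes\cO_Y$, so its dual is globally generated. This proves \eqref{eq:nef}.

\subsection*{Step 3: The curve $\Gamma$}
As $\hat q$ has no zeros, $Y\to S$ has finite fibres, so every component of $Y$ maps onto $S$. On each component (taken reduced), $g$ is a section of a line bundle of class $3\sigma+(d-6)h$, and this section is nonzero by Lemma~\ref{lem:monge}. Add up the zero divisors of these sections, weighted by the multiplicities of the components in $Y$. This gives an effective $1$-cycle $\Gamma$ with support $\{g=0\}\subset Y$ and numerical class
\begin{align*}
\Gamma&\equiv\bigl(2\sigma+(d-4)h-\Delta\bigr)\bigl(3\sigma+(d-6)h\bigr)\\
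&\equiv 6\sigma^2+(5d-24)h\sigma+(d-4)(d-6)h^2-3\Delta\sigma .
\end{align*}

The class $\sigma$ has degree $1$ on the fibres of $P\to S$. It satisfies $\sigma^2+c_1(\cT)\sigma+c_2(\cT)=0$ \cite[Remark~3.2.4]{Fu}, which by \eqref{eq:chern} means $\sigma^2=dh\sigma-(d^2-2d+2)h^2$. Hence, on $P$,
\begin{gather*}
h^3=0,\qquad h^2\sigma=d,\qquad h\sigma^2=d^2,\qquad \sigma^3=2d(d-1),\\
h\Delta\equiv0,\qquad \Delta\sigma^2=0,\qquad \Delta^2\sigma=-\sum m_i^2 .
\end{gather*}
It follows that
\begin{align*}
h\cdot\Gamma&=6d^2+(5d-24)d=d(11d-24),\\
\sigma\cdot\Gamma&=12d(d-1)+(5d-24)d^2+d(d-4)(d-6)=2d(d-3)(3d-2),\\
\Delta\cdot\Gamma&=3\sum m_i^2 .
\end{align*}

\subsection*{Step 4: Subtract the lines}
For a line $L\subset X$, let $\tilde L\subset P$ be the curve of pairs $(s,L)$ with $s$ on the strict transform of $L$. All the $f_j(x,v)$ vanish when $x$ and $v$ span $L$, and $\tilde L$ does not lie over the support of $\Delta$. So $\hat q$ and $g$ vanish on $\tilde L$, and $\tilde L$ is a component of $\Gamma$. Distinct lines give distinct components. Therefore
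\[
R=\Gamma-\sum_{L\subset X}\tilde L
\]
is an effective (possibly zero) $1$-cycle on $Y$.

We have $h\cdot\tilde L=1$. We have $\sigma\cdot\tilde L=0$ because $\tilde L$ maps to a point of the Grassmannian. Finally, $\sum_LE_i\cdot\tilde L=n_i$ because the strict transforms of lines are smooth. Thus
\[
h\cdot R=d(11d-24)-\ell,\qquad \sigma\cdot R=2d(d-3)(3d-2),
\]
and, by \eqref{eq:nm},
\[
\Delta\cdot R=\sum m_i(3m_i-n_i)\ge0 .
\]
Applying \eqref{eq:nef} to $R$ gives
\[
(3d-4)\bigl(d(11d-24)-\ell\bigr)\ \ge\ \sigma\cdot R+\Delta\cdot R\ \ge\ 2d(d-3)(3d-2).
\]
This is \eqref{eq:main}. Since $d\ge3$ and $3d-2>3d-4>0$, it implies
\[
\ell\le d(11d-24)-2d(d-3)=9d(d-2)\le 11d^2-30d+18,
\]
and the theorem is proved. \qed

\end{document}
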